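\documentclass{amsart}
\usepackage{amssymb,amsthm}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\BW}{\mathbf{W}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SZ}{\mathcal{Z}}
\newcommand{\FL}{\mathfrak{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ar}{\mathsf{a}}
\newcommand{\vn}[1]{\lVert#1\rVert}
\newcommand{\IP}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Bel}{Bel}
\DeclareMathOperator{\ends}{ends}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title[Willmore flow of surfaces with arbitrary energy]{Willmore flow of surfaces with arbitrary energy: Area bounds and unique limits}
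\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study the Willmore flow of closed surfaces with no restriction on energy, genus or symmetry.
In $\R^n$ we prove that every flow has finite $L^2$-length, and that its area stays between two positive multiples of the initial area.
The multiples depend only on $n$, the topology and a bound for the initial energy.
The flow therefore never shrinks to a point, blows down or escapes to infinity, and it has a unique non-zero limit at its maximal time even when singularities form.
In a closed Riemannian 3-manifold we show that positive sectional curvature prevents collapse of the area, and that collapse at a finite time $T$ forces the area to be $O(T-t)$.
The results follow from a gradient inequality for the Willmore energy which holds near every energy level, regardless of bubbling and of degeneration of the conformal class.
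\end{abstract}

\maketitle

\section{Introduction}

Suppose $\Sigma$ is a closed connected surface and $f:\Sigma\to N$ is a smooth immersion, where $N$ is either $\R^n$, $n\ge3$, or a Riemannian 3-manifold.
Write $A$ for the second fundamental form, $A^o$ for its tracefree part, $H$ for the mean curvature vector, $d\mu$ for the induced measure and $|\Sigma|$ for the area.
The Willmore functional
\[
\SW(f)=\frac14\int_\Sigma|H|^2\,d\mu
\]
has $L^2$-gradient $\frac12\BW(f)$, where
\[
\BW(f)=\Delta^\perp H+\IP{A^o_{ij}}{H}A^o_{ij}+\overline{\rm Ric}(\nu,\nu)H\,.
\]
Here $\nu$ is a unit normal, and the last term is absent in $\R^n$.
By a \emph{Willmore flow} we mean a smooth solution $f:\Sigma\times[0,T)\to N$, with $T\le\infty$ maximal, of
\begin{equation}\label{EQwf}
\partial_tf=-\BW(f)\,.
\end{equation}

The lifespan theorems of Kuwert and Sch\"atzle \cite{KS2} in $\R^n$, and of Metzger, Wheeler and Wheeler \cite{MWW} and Link \cite{Link} in Riemannian spaces, control the flow while curvature does not concentrate.
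They leave open what happens to the surface as a whole.
In $\R^n$ the energy is invariant under similarities, so its decrease does not obviously prevent the surface from shrinking to a point, growing without bound, drifting away, or oscillating between different limits.
Our main result is that none of these occurs.

\begin{thm}[Finite length and unique limit]\label{TMmain}
For each $\Sigma$, $n$ and $\Lambda<\infty$ there is a constant $c$ such that every Willmore flow $f:\Sigma\times[0,T)\to\R^n$ with $\SW(f_0)\le\Lambda$ has the following properties.
\begin{enumerate}
\item[(a)] All the surfaces $f_t(\Sigma)$ lie in one ball of radius $c|\Sigma|_0^{1/2}$, and
\[
\int_0^T\vn{\partial_tf}_{L^2(d\mu)}\,dt\le c|\Sigma|_0\,,\qquad
\frac1c|\Sigma|_0\le|\Sigma|_t\le c|\Sigma|_0\quad\text{for all }t<T.
\]
\item[(b)] As $t\to T$ the surfaces converge as varifolds to a non-zero integral varifold, and in Hausdorff distance to its support. No subsequence, rescaling or translation is needed.
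\item[(c)] If $T=\infty$, the limit is a finite sum of closed branched Willmore surfaces.
\end{enumerate}
\end{thm}

A closed branched Willmore surface is here a conformal Willmore immersion of a finitely punctured closed Riemann surface which at each puncture is asymptotic, up to a similarity, to $z\mapsto z^m$ for some $m\ge1$.
Theorem \ref{TMmain} turns the concentration-compactness alternative into a statement about convergence.

\begin{cor}[Concentration or convergence]\label{CYalt}
There is an $\varepsilon(n)>0$ such that each Willmore flow in $\R^n$ satisfies exactly one of the following.
\begin{enumerate}
\item[(a)] $T=\infty$, and up to reparametrisation $f_t$ converges smoothly to a Willmore immersion of $\Sigma$.
\item[(b)] There are $t_j\to T$, $\rho_j\to0$ and a convergent sequence $x_j\in\R^n$ with $\int_{f_{t_j}^{-1}(B_{\rho_j}(x_j))}|A|^2d\mu\ge\varepsilon(n)$.
\end{enumerate}
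In particular, every flow with bounded curvature converges smoothly.
\end{cor}

In curved spaces the area can collapse.
A small geodesic sphere in a hyperbolic manifold moves by $\partial_tf=2H$, and it disappears in finite time with area asymptotic to $32\pi(T-t)$.
Both parts of the next theorem should be compared with this example.

\begin{thm}[Collapse in a Riemannian 3-manifold]\label{TMriem}
Let $f$ be a Willmore flow in a closed smooth Riemannian 3-manifold $N$.
\begin{enumerate}
\item[(a)] If $N$ has positive sectional curvature, then $\inf_{t<T}|\Sigma|_t>0$.
\item[(b)] If $T<\infty$ and $\inf_{t<T}|\Sigma|_t=0$, then $|\Sigma|_t\le c(T-t)$ for some $c<\infty$.
\end{enumerate}
\end{thm}

All of these results come from one inequality.
Let $\log_p$ be the $p$-fold iterated logarithm, and for small $e>0$ set
\[
\psi_p(e)=e\,\log_1\tfrac1e\cdots\log_{p-1}\tfrac1e\,\big(\log_p\tfrac1e\big)^2\,.
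\]
Then $1/\psi_p$ is the derivative of $1/\log_p\frac1e$, and so is integrable at zero.

\begin{thm}[Gradient inequality]\label{TMgrad}
For each $\Sigma$, $n$ and $E_0\in\R$ there are $p\in\mathbb N$ and $e_0>0$ such that every immersion $f:\Sigma\to\R^n$ with $0<|\SW(f)-E_0|<e_0$ satisfies
\[
|\Sigma|\,\vn{\BW(f)}_{L^2(d\mu)}\ge\psi_p\big(|\SW(f)-E_0|\big)\,.
\]
\end{thm}

The only hypothesis concerns the value of the energy. The immersion need not be close to any given surface or bubble tree.

\begin{rmk}[Earlier work]
Smooth convergence is known in $\R^3$ for spheres \cite{KS1,KS3} and for tori of revolution \cite{DMSS} of energy at most $8\pi$, and it fails above this level \cite{Blatt}.
Kuwert and Scheuer \cite{KSch} bound the area and barycentre for nearly round spheres.
Ahmedou and Jakob \cite{AJ} obtain finite length for Hopf tori under the flow of the conformal energy in $S^3$.
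In the general theory, blow-downs have had to be admitted as a possibility \cite{CFS,LN}, and control of the diameter or the area appears as a hypothesis \cite{DMSS,DMRS}.
Closedness is essential: with clamped boundary, Blatt and Schlierf \cite{BS} give flows with bounded curvature and unbounded diameter.

Chill, Fa\v sangov\'a and Sch\"atzle \cite{CFS} proved a \L ojasiewicz--Simon inequality near a fixed smooth Willmore immersion.
For harmonic maps and $H$-surfaces, inequalities allowing certain bubble configurations are due to Topping \cite{To}, Malchiodi, Rupflin and Sharp \cite{MRS}, Rupflin \cite{Ru} and Waldron \cite{Wa}.
\end{rmk}

\begin{rmk}
Our constants come from compactness arguments and are not explicit.
We make no claim about uniqueness of the bubbles, or about smoothness of the limit when $T<\infty$.
\end{rmk}

Let us outline the proof of Theorem \ref{TMgrad}.
In Section \ref{SCdec} we split almost critical surfaces into convergent pieces and nearly flat necks.
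The use of residues and decay estimates on necks follows Bernard and Rivi\`ere \cite{BR}, Laurain and Rivi\`ere \cite{LR}, and Li and Yin \cite{LY}.
In Section \ref{SCneck} we show that exact Willmore necks of length $L$ depend analytically on $1/L$ and $Le^{-L/2}$.
The tool is the loop group method of Uhlenbeck \cite{Uh} and Dorfmeister, Pedit and Wu \cite{DPW}, which H\'elein \cite{He} applied to Willmore surfaces.
Traizet \cite{Tr} used this method to open nodes, and boundary formulae for the energy related to ours appear in \cite{BQ,HHT}.
In Section \ref{SCfin} we replace the almost critical surfaces by members of a finite-dimensional family definable in an o-minimal structure, and conclude by an argument of Kurdyka \cite{Ku}.
Section \ref{SCproof} treats the flow.

\section{Notation and setting.}

Passing to the double cover, we may assume that $\Sigma$ is oriented.
The ambient space is $\R^n$ until Lemma \ref{LMflatten}.
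We write $\vn{\cdot}_2$ for the norm of $L^2(d\mu)$, and $H^j=W^{j,2}$.
By Gauss--Bonnet,
\begin{equation}\label{EQgb}
\int_\Sigma|A|^2d\mu=4\SW-4\pi\chi(\Sigma)\,,\qquad\int_\Sigma|A^o|^2d\mu=2\SW-4\pi\chi(\Sigma)\,.
\end{equation}
Simon's monotonicity formula \cite{Si} gives
\begin{equation}\label{EQsimon}
\mu(f^{-1}(B_\rho))\le c\SW\rho^2\,,\qquad(\diam f(\Sigma))^2\le c\SW|\Sigma|\,,
\end{equation}
and, for balls centred on the surface,
\begin{equation}\label{EQsimon2}
1\le c\rho^{-2}\mu(f^{-1}(B_\rho))+c\int_{f^{-1}(B_\rho)}|H|^2d\mu\,.
\end{equation}
There is an $\varepsilon_0(n)>0$ such that, if $0\le\chi\le1$, $|\nabla\chi|\le c_\chi$ and $\int_{[\chi>0]}|A|^2d\mu\le\varepsilon_0$, then
\begin{multline}\label{EQks}
\int_\Sigma\big(|\nabla^2A|^2+|A|^2|\nabla A|^2+|A|^6\big)\chi^4d\mu+c_\chi^2\int_\Sigma|\nabla A|^2\chi^2d\mu\\
\le c\int_\Sigma|\BW|^2\chi^4d\mu+cc_\chi^4\int_{[\chi>0]}|A|^2d\mu\,.
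\end{multline}
This is \cite[Proposition 2.6]{KS1} combined with \cite[Lemma 4.2]{KS2} and an integration by parts.

If the induced metric is $e^{2u}g_0$ with $g_0$ smooth, then $\Delta_{g_0}f=e^{2u}H$, and hence
\begin{equation}\label{EQell}
\Delta_{g_0}^2f=e^{4u}\BW(f)+\mathcal F(\nabla f,\nabla^2f,\nabla^3f)\,,
\end{equation}
where $\mathcal F$ is smooth and is affine in $\nabla^3f$.

\begin{lem}\label{LMlocal}
Suppose $\SW(f)\le\Lambda$. Let the unit disc $D_1$ be a conformal chart with metric $e^{2u}|dz|^2$ and $\int_{D_1}|A|^2d\mu\le\varepsilon_0$, and put $r=e^{u(0)}$.
Then $|u-u(0)|\le C$ on $D_{3/4}$. If $r^2\vn{\BW}_2\le1$, then on $D_{1/2}$
\[
r|A|\le C\big(\vn{A}_{L^2(D_1,d\mu)}+r^2\vn{\BW}_2\big)\,,\qquad\vn{f-f(0)}_{H^4}\le Cr\,.
\]
Here $C=C(n,\Lambda)$.
\end{lem}

\begin{proof}
After decreasing $\varepsilon_0$, the estimate of M\"uller and \v Sver\'ak (see \cite[Corollary 2.4]{KL}) gives a harmonic function $h$ with $|u-h|\le1$.
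We claim that $(\frac78-|z|)|\nabla h|\le C$.
If not, rescale a sequence of counterexamples about a maximum point of this quantity so that $|\nabla h(0)|=1$, and dilate $f$ so that $h(0)=0$.
By Liouville's theorem a subsequence satisfies, after a rotation, $h\to\operatorname{Re}z$ locally uniformly on $\C$.
The rectangle $[-R,0]\times[0,R]$ then has area at least $R/c$, while the diameter of its image is bounded independently of $R$.
For large $R$ this contradicts \eqref{EQsimon}.

The bound on $u$ follows. Then \eqref{EQks} with the Kato and Sobolev inequalities bounds $|A|$.
Elliptic estimates for $-\Delta u=Ke^{2u}$ and $\Delta f=e^{2u}H$ give the bound in $H^4$.
\end{proof}

By \eqref{EQell} and Rellich's theorem, a sequence $(f-f(0))/r$ as in the lemma with $r^2\vn{\BW}_2\to0$ subconverges \emph{strongly} in $H^4_{loc}$ to a smooth Willmore immersion.

On cylinders we use $\zeta=s+i\theta$ with $\theta\in S^1=\R/2\pi\mathbb Z$, and an interval $I$ also stands for $I\times S^1$.
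For integers $m\neq0$ and $0<\kappa<1$ put
\[
Z_m(\zeta)=(e^{-m\zeta},0)\in\C\times\R^{n-2}\,,\qquad\omega(s)=e^{-\kappa s}+e^{-\kappa(L-s)}\,.
\]

Let $S_v$ be finitely many connected, finitely punctured closed Riemann surfaces, whose cylindrical ends $[0,\infty)$ are grouped in pairs $e$.
Let $g_\beta$, for small $\beta\in\R^d$, be an analytic family of smooth metrics on their union, equal to $|d\zeta|^2$ on the ends, with $g_0$ conformal.
Truncate each pair of ends to $[0,L_e]$ and identify the two by $\zeta\mapsto L_e-\zeta$.
This gives a closed surface $S(\beta,L)$ with \emph{necks} $[0,L_e]$.
We use the Deligne--Mumford theorem in plumbing coordinates \cite{HK}: a sequence of stable marked Riemann surfaces of fixed type has a subsequence of the form $S(\beta_k,L_k)$ with $\beta_k\to0$ and $L_{e,k}\to\infty$.
The $S_v$ are the components of the nodal limit, with the nodes removed.
We have rotated the end coordinates so that the twist angles tend to zero, and included these angles in $\beta$ as shears of fixed annuli.

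Finally, \emph{definable} means definable in the structure $\R_{\rm an,exp}$, which is generated by the exponential function and by restrictions of analytic functions to compact cubes.
It is o-minimal, and each definable function of one variable is eventually bounded by an iterate of $\exp$ \cite{DM1}.
We also use definable choice, and the fact that definable functions of one variable are piecewise $C^1$ and monotone \cite{DM2}.

\section{Decomposition of almost critical surfaces.}\label{SCdec}

Let $f_k:\Sigma\to\R^n$ be immersions with
\begin{equation}\label{EQseq}
0\in f_k(\Sigma)\,,\qquad|\Sigma|_{f_k}=1\,,\qquad\SW(f_k)\le\Lambda\,,\qquad G_k:=\vn{\BW(f_k)}_2\to0\,.
\end{equation}
We pass to subsequences freely. Constants $C$ may depend on the sequence, but not on $k$.

\begin{prop}[Decomposition]\label{PRdec}
Along a subsequence, $f_k$ is a conformal immersion of $S(\beta_k,L_k)$ with $\beta_k\to0$ and $L_{e,k}\to\infty$, and the following hold.
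\begin{enumerate}
\item[(a)] There are bounded $a_{v,k}\in\R^n$ and $r_{v,k}>0$ such that $(f_k-a_{v,k})/r_{v,k}$ converges in $H^4_{loc}(S_v)$ to a smooth conformal Willmore immersion $f_v$.
\item[(b)] On each neck $[0,L]$, suitably directed, there are $m\ge1$, $\kappa\in(0,1)$ and similarities $T_k$ of $\R^n$ such that
\[
e^{ms}\big(|T_k^{-1}f_k-Z_m|+|\nabla(T_k^{-1}f_k-Z_m)|\big)\le C\omega(s)\,.
\]
Moreover $e^{ms}(T_k^{-1}f_k-Z_m)$ is bounded in $H^4$ on segments of unit length. It tends to zero in $H^4$ on such segments if their distance from both ends tends to infinity.
\end{enumerate}
\end{prop}

We call $s=0$ the \emph{outer} end of the neck and $s=L$ the \emph{inner} end.
The obstruction to (b) is a slow rotation of the tangent plane along the neck.
It is excluded by testing with a dilation on all necks of a given scale at once.

\begin{lem}\label{LMdecay}
There are $\varepsilon_1,\kappa,C>0$, depending only on $n$ and $\Lambda$, with the following property.
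Let $\SW(f)\le\Lambda$, let $U\subset\Sigma$ be a compact subsurface, and let $\rho=|f-a|$ for some $a\in\R^n$.
Suppose that $\rho\ge R_+$ on $\partial U$, that $R_+^2\vn{\BW}_2\le1$, and that
\[
\Theta(R):=\sup_{U\cap[\rho=R]}\big(\rho|A|+\rho^{-1}|(f-a)^\perp|\big)\le\varepsilon_1\qquad\text{for }0<R_-\le R<R_+\,.
\]
Then $\Theta(R)\le Cw(R)$ on this interval, where $w(R)=(R/R_+)^\kappa+(R_-/R)^\kappa$.
\end{lem}

\begin{proof}
The function $\rho$ has no critical point in $U\cap[R_-\le\rho<R_+]$, so this set is a union of annuli.
Let $m_0\ge1$ bound the area ratios $\mu(f^{-1}(B_R))/\pi R^2$, and take $\kappa=1/(2m_0)$.

Suppose the claim fails with $\varepsilon_1=1/j$ and $C=j$ for every $j$.
Translate and dilate so that $a=0$ and $\Theta/w$ is at least half its supremum at $R=1$. Put $\Theta_j=\Theta(1)$.
Then $\Theta_j\to0$ and $w(1)=o(\Theta_j)$. Hence $R_-\to0$, $R_+\to\infty$, and
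\begin{equation}\label{EQblow}
\Theta(R)\le2\Theta_j\max(R,1/R)^\kappa\,,\qquad\vn{\BW}_2\le w(1)^2=o(\Theta_j^2)\,.
\end{equation}
On compact ranges of $\rho$, each annulus is therefore an $m$-valued graph over a plane through the origin. The multiplicities $m$ sum to at most $m_0$.
By \eqref{EQblow} and \eqref{EQks} the graph functions are $O(\Theta_j)$ in $H^4_{loc}$.
After division by $\Theta_j$ they subconverge in $C^2_{loc}$ to biharmonic functions $\phi$ on $m$-fold covers of $\C\setminus\{0\}$.
At least one of these is not linear, and all satisfy $|\phi-r\partial_r\phi|\le2r\max(r,1/r)^\kappa$.

The Fourier modes of $\phi$ are combinations of $r^{\pm l/m}$ and $r^{2\pm l/m}$, $l\in\mathbb N_0$, with a logarithm when two exponents coincide.
The growth bound leaves only the exponent $1$.
So in polar coordinates $(r,\vartheta)$ each $\phi$ is a linear function plus $b(\vartheta)\,r\log r$, where $b''=-b$. For at least one annulus $b\neq0$.

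Let $\chi=\chi(\rho)$ equal $1$ for $\rho\le1$ and $0$ for $\rho\ge2$. Vary $f$ by the field $X=\chi f$ on $U$, extended by zero.
The metric varies by $2\chi g_{ij}+\chi_i\IP{f}{f_j}+\chi_j\IP{f}{f_i}$, and $(\Delta X)^\perp=(\Delta\chi)f^\perp+\chi H$. Therefore
\[
2\int\IP{\BW}{X}d\mu=\int_U2\Delta\chi\IP{H}{f^\perp}-4\IP{H}{A(\nabla\chi,f^\top)}+|H|^2\IP{\nabla\chi}{f^\top}\,d\mu\,.
\]
The left side is $o(\Theta_j^2)$ by \eqref{EQblow} and \eqref{EQsimon}.
After division by $\Theta_j$, the quantities $H$, $f^\perp$ and $A(\partial_r,\partial_r)$ converge to $2b/r$, $-rb$ and $b/r$.
So the right side, divided by $\Theta_j^2$, converges to
\[
-4\sum\int|b|^2d\vartheta\int_0^\infty\Big(\Delta\chi+\frac{\chi'}r\Big)r\,dr=4\sum\int|b|^2d\vartheta>0\,,
\]
where the sums run over the annuli. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PRdec}]
\emph{Step 1: marking.}
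The measures $\nu_k=|A_k|^2\mu_k$ have bounded mass by \eqref{EQgb}. Fix a small $\varepsilon_2>0$.
Mark three points and take the Deligne--Mumford limit, together with the weak limits of $\nu_k$ on the $S_v$.
By Lemma \ref{LMlocal}, every atom of these limits has mass at least $\varepsilon_0$.

If there is an atom, choose near it a coordinate disc of least radius with $\nu_k$-mass $\varepsilon_0/2$. Mark its centre and one boundary point.
In the rescaled coordinate, unit discs have mass at most $\varepsilon_0/2$. So the new limit has a new component carrying non-atomic mass at least $\varepsilon_0/2$.
If a neck contains unit segments of mass at least $\varepsilon_2$ whose distance from both ends tends to infinity, mark a point in them. The new component carries an atom or non-atomic mass at least $\varepsilon_2$.

Old components and their non-atomic mass persist when points are added, so the process stops.
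There are then no atoms, and Lemma \ref{LMlocal} gives (a), with $a_{v,k}$ and $r_{v,k}$ the values of $f_k$ and $|df_k|$ at a fixed point of $S_v$.
After moving the origins of the ends, every unit segment of a neck has mass at most $\varepsilon_2$.

\emph{Step 2: shape of the necks.}
Consider a normalised limit of unit segments, with $\varepsilon_2\to0$ and with $k$ and the distance from the ends tending to infinity.
By Lemma \ref{LMlocal} it is a conformal immersion of $\R\times S^1$ with $A=0$, whose conformal factor $u$ is harmonic with $|\nabla u|\le C(n,\Lambda)$.
It is therefore similar to $Z_m$ for a bounded integer $m\ne0$.

Thus, if we fix $\varepsilon_2$ small and move the origins again, $f_k$ is on every unit segment as close in $C^2$ as we wish to a similar copy of some $Z_m$.
The integer $m$ is constant along the neck. We direct the neck so that $m\ge1$, and then $\partial_su\le-\frac12$.
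In particular the scales $r_{v,k}$ of the inner and outer components satisfy $r_{\rm in}/r_{\rm out}\to0$.
The mean of $f_k$ over a circle has $s$-derivative small compared with $e^u$.
Integrating from the inner end gives the following: if $a$ lies within distance $O(r_{\rm in})$ of the image of the inner end, then beyond a fixed distance from that end
\begin{equation}\label{EQcone}
\rho=|f_k-a|\text{ is comparable to }e^u\,,\qquad\rho|A|+\rho^{-1}|(f_k-a)^\perp|\le\varepsilon_1\,.
\end{equation}

\emph{Step 3: decay of curvature.}
Assume that all ratios $r_{v,k}/r_{v',k}$ converge in $[0,\infty]$.
Whenever $r_{\rm in}\ll r_{v,k}\ll r_{\rm out}$ for a neck and a component, subdivide the neck by inserting a component $\R\times S^1$ where $e^u$ is comparable to $r_{v,k}$.
This creates no new scales. Afterwards no scale lies strictly between those at the two ends of a neck.

Fix a neck. Let $U_0$ be the connected component containing its inner end of the union of all pieces of scale $O(r_{\rm in})$ and the necks between them.
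The image of $U_0$ has diameter $O(r_{\rm in})$.
Each neck leaving $U_0$ has its inner end there, and its two scales are comparable to $r_{\rm in}$ and $r_{\rm out}$.
Let $U$ be the union of $U_0$ and these necks, and take $a\in f_k(U_0)$.
By \eqref{EQcone}, Lemma \ref{LMdecay} applies with $R_-=C_0r_{\rm in}$ and $R_+=r_{\rm out}/C_0$ for a large constant $C_0$.
After halving $\kappa$ we obtain $e^u|A|\le C\omega$ on the neck.

\emph{Step 4: the parametrisation.}
Put $\eta=e^{m\zeta}\partial_\zeta f_k$ and $\varpi=2\partial_\zeta u+m$. By Step 2, $\varpi$ is small. The Gauss formulae give
\[
d\eta=\varpi\eta\,d\zeta+O(\omega)|\eta|\,,\qquad\partial_{\bar\zeta}\varpi=O(\omega^2)\,.
\]
The Cauchy kernel of the cylinder, minus its mean over circles, decays like $e^{-|s|}$.
So $\varpi$ differs from its circle mean $\varpi_0(s)$ by $O(\omega)$.
Periodicity of $\eta$ then gives $e^{2\pi i\varpi_0}=1+O(\omega)$. Hence $\varpi=O(\omega)$ and $|d\eta|\le C\omega|\eta|$.
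Integrating from the middle, $|\eta-\eta(L/2)|\le C\omega|\eta(L/2)|$.

The vector $\eta(L/2)$ is isotropic. So there is a similarity $T_k$ for which $T_kZ_m$ and $f_k$ have the same differential at $\zeta=L/2$ and the same value at $\zeta=L$.
Integration from the inner end proves the inequality in (b). The statements about $H^4$ follow from Lemma \ref{LMlocal} and strong compactness.
\end{proof}

\section{Analytic structure of Willmore necks.}\label{SCneck}

For a map $F$ on a neck of length $L$ and a bounded interval $I$, set
\[
\ends_IF=\big(F(\zeta),\,e^{mL}F(L-\zeta)\big)_{\zeta\in I}\,,\qquad\ell=1/L\,,\qquad\tau=Le^{-L/2}\,.
\]
Note that $\ends_IZ_m$ is independent of $L$, and that $e^{-L/2}=\ell\tau$.
We call a function of $L$ \emph{analytic in $(\ell,\tau)$} if it is the restriction of a real-analytic function on a neighbourhood of $0\in\R^2$.
Let $\fg=\mathfrak{so}(n+1,1)$.

\begin{prop}[Analytic family of necks]\label{PRneck}
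Fix $m\ge1$ and $\kappa\in(0,1)$.
There are a ball $\mathcal U$ in a real Hilbert space and, for $x\in\mathcal U$ and large $L$, real-analytic maps $F_{x,L}:(0,L)\to\R^n$ and $J_{x,L}:(0,L)\to\C$ with the following properties.
\begin{enumerate}
\item[(a)] They depend smoothly on $(x,L)$, and $F_{x,L}$ is an immersion on $[1,L-1]$.
The maps $\ends_{[1,2]}F_{x,L}$ and $(J_{x,L}(\zeta),J_{x,L}(L-\zeta))_{\zeta\in[1,2]}$ are analytic in $(x,\ell,\tau)$ with values in $H^7$.
\item[(b)] There is an analytic map $\SK$ from a neighbourhood of $(\ends_{[-1,1]}Z_m,0,0,0)$ in $H^6\times\fg^\C\times\R^2$ to $\mathcal U$ such that the following holds.
Let $f$ be a conformal Willmore immersion of $[-1,L+1]$ with
\begin{equation}\label{EQsmallneck}
e^{ms}|\nabla^j(f-Z_m)|\le\varepsilon\,\omega(s)\qquad(0\le j\le6)\,,
\end{equation}
where $\varepsilon$ is small and $L$ is large.
Then for some $y\in\fg^\C$ with $|y|\le C\varepsilon$, the point $x=\SK(\ends_{[-1,1]}f,y,\ell,\tau)$ satisfies
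\[
F_{x,L}=f\,,\qquad\partial_{\bar\zeta}J_{x,L}\,ds\,d\theta=|A^o|^2d\mu\,.
\]
\end{enumerate}
\end{prop}

We do not claim that every $F_{x,L}$ is Willmore. That equation will be imposed on a collar and will then propagate by analyticity.

\begin{proof}
\emph{Step 1: the conformal Gauss map.}
Give $\R\times\R^n\times\R$ the quadratic form $|\xi|^2-2\xi_0\xi_\infty$, and lift $f$ to the null vector $\hat f=(1,f,|f|^2/2)$. Put
\[
V={\rm span}(\hat f,\hat f_s,\hat f_\theta,\Delta\hat f)\,,\qquad\Pi={\rm span}_\C(\hat f,\partial_{\bar\zeta}\hat f)\,.
\]
Let $\SN\in\fg^\C$ be the part of $\partial_\zeta$ which interchanges $V$ and $V^\perp$.
It is an analytic function of the 3-jet of $f$, is equivariant under dilations, and vanishes for $Z_m$.

Suppose $f$ is conformal.
Then $\Pi$ is maximal isotropic in $V^\C$ and is orthogonal to $\partial_{\bar\zeta}^2\hat f$. So $\Pi$ is preserved by $\partial_{\bar\zeta}-\bar\SN$.
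It is classical (see \cite[Section 1]{BQ}) that $\tr(\SN\bar\SN)=-\frac12|A^o|^2e^{2u}$, and that for Willmore $f$ the form
\[
\alpha=(\lambda^{-1}-1)\SN\,d\zeta+(\lambda-1)\bar\SN\,d\bar\zeta
\]
satisfies $d\alpha+\alpha\wedge\alpha=0$ for all $\lambda\in\C\setminus\{0\}$.

Let $D={\rm diag}(1,0,\dots,0,-1)\in\fg$ and $\delta(\zeta)=e^{m\zeta D}$. Then $\delta(s)$ represents dilation by $e^{-ms}$.
Write $\xi=\xi^{(1)}+\xi^{(0)}+\xi^{(-1)}$ for the decomposition of $\fg^\C$ into eigenspaces of ${\rm ad}\,D$.
For a matrix $Q$ let $Q^{[s]}=\delta(s)^{-1}Q\delta(s)$, so that $\xi^{[s]}=\sum_je^{-jms}\xi^{(j)}$.

For $Z_m$ we have $\Pi=\delta(\zeta)\Pi_0$, where $\Pi_0$ is spanned by $(1,\bar{\mathbf e},0)$ and $(0,\mathbf e,\frac12)$, with $\mathbf e=\frac12(1,i,0,\dots,0)$.
Choose a holomorphic chart $\sigma\mapsto\Pi_\sigma$, $\sigma\in\C^{2n}$, of the complex Grassmannian centred at $\Pi_0$.
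Every plane $\Pi'$ near the circle $\{\delta(i\theta)\Pi_0\}$ contains exactly one vector $(1,\xi,\xi_\infty)$ with $\xi_1,\xi_2$ real.
The map $X(\Pi')=\operatorname{Re}\xi$ is real-analytic, and under \eqref{EQsmallneck}
\begin{equation}\label{EQrecover}
f=e^{-ms}X\big(\delta(s)^{-1}\Pi\big)\,.
\end{equation}

\emph{Step 2: loops.}
Let $\FL=H^1(\{|\lambda|=1\},\fg^\C)$.
Let $\FL_-$ and $\FL_+$ be the subalgebras of loops containing only negative, respectively only non-negative, powers of $\lambda$.
Let $\FL_\R$ be the subalgebra of $\fg$-valued loops vanishing at $\lambda=1$. Note that $\alpha$ takes values in $\FL_\R$. We have
\[
\FL=\FL_-\oplus\FL_+=\FL_\R\oplus\FL_+\,,
\]
and we write $\xi_-$ for the $\FL_-$-part of $\xi$.
By the inverse function theorem, for small $\xi\in\FL$ the loop $e^\xi$ has unique factorisations near the identity in $\exp\FL_-\cdot\exp\FL_+$ (Birkhoff) and in $\exp\FL_\R\cdot\exp\FL_+$ (Iwasawa). The factors are real-analytic in $\xi$.

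We factorise a loop $Q$ whenever some $Q^{[s]}$ is near the identity, by factorising $Q^{[s]}$ and conjugating back.
Conjugation by $\delta(s)$ preserves all three subalgebras, so the result is locally independent of $s$.

\emph{Step 3: construction of $F$ and $J$.}
Let $x=(h,b,\sigma)$. Here $b\in\FL_-$, while $h=(h_j)$ and $\sigma=(\sigma_j)$ are two-sided sequences in $\FL_-$ and $\C^{2n}$, with squared norm $\sum(1+j^2)|\cdot|^2$. Put
\begin{equation}\label{EQseries}
h(\zeta)=\ell h_0+\sum_{j\ge1}\big(h_je^{-j\zeta}+h_{-j}e^{j(\zeta-L)}\big)\,,
\end{equation}
and define $\sigma(\zeta)$ in the same way but without the factor $\ell$.
There are a unique constant $B\in\FL_\R$ and a unique periodic holomorphic $q(\zeta)\in\FL_-$ with
\begin{equation}\label{EQq}
q'-iB_-=\delta h\delta^{-1}\,,\qquad\frac1{2\pi}\int_0^{2\pi}q\,d\theta=b^{(1)}+b^{(0)}+e^{-mL}b^{(-1)}\,.
\end{equation}
Indeed, taking means gives $-iB_-=h_m^{(1)}+\ell h_0^{(0)}+e^{-mL}h_{-m}^{(-1)}$, and the other modes are integrated by dividing by non-zero integers. In particular
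\[
|B|_*:=|B^{(1)}|+L|B^{(0)}|+e^{mL}|B^{(-1)}|\le C|x|\,,\qquad|q(\zeta)^{[s]}|\le C|x|\,.
\]

We next construct a solution $M$ of $M'=-iBM$, depending only on $B$, which is near the identity along the whole neck.
The loop $\tilde B=-iLB^{[L/2]}$ has size $O(|B|_*)$. It is real-linear in $h$ and polynomial in $(\ell,\tau)$.
By the implicit function theorem there are unique small $\tilde c,\tilde d\in\FL$, analytic in $\tilde B$, with
\[
e^{\tilde B}e^{\tilde c}=e^{\tilde d}\,,\qquad\tilde c=\tilde c^{(-1)}\,,\qquad\tilde d^{(-1)}=0\,.
\]
Define $M$ by
\begin{equation}\label{EQM}
M(\zeta)^{[L/2]}=e^{\ell\zeta\tilde B}e^{\tilde c}=e^{\ell(\zeta-L)\tilde B}e^{\tilde d}\,.
\end{equation}
Let $\xi$ be the logarithm of this expression, for $-1\le s\le L+1$ and $|\theta|\le4\pi$.
The conditions $\xi^{(1)}=0$ and $\xi^{(-1)}=0$ each define a subalgebra. The two formulae in \eqref{EQM} therefore give
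\[
|\xi^{(1)}|\le C|\zeta|e^{-mL/2}|B|_*\,,\qquad|\xi^{(-1)}|\le C|\zeta-L|e^{-mL/2}|B|_*\,,
\]
and also $|\xi^{(0)}|\le C|B|_*$. Since $|\zeta|e^{-ms}$ and $|\zeta-L|e^{-m(L-s)}$ are bounded,
\begin{equation}\label{EQMsmall}
|M(\zeta)^{[s]}-I|\le C|B|_*\,.
\end{equation}

Set $\Phi=Me^q$ and take its Iwasawa factorisation
\[
\Phi=EP\,,\qquad P=P_0(I+\lambda P_1+\cdots)\,.
\]
We have $\Phi(\zeta+2\pi i)=e^{2\pi B}\Phi(\zeta)$ with $B\in\FL_\R$, so $P$ is periodic. So is the holomorphic function
\begin{equation}\label{EQxi}
\Xi:=(\Phi^{-1}\Phi')_-=-i(\Phi^{-1}B\Phi)_-+e^{-q}(e^q)'\,.
\end{equation}
With $\Xi_{-1}$ the coefficient of $\lambda^{-1}$ in $\Xi$, define
\[
F_{x,L}=e^{-ms}X\big(P_0^{[s]}\delta(i\theta)\Pi_{\sigma(\zeta)}\big)\,,\qquad J_{x,L}=2\tr(\Xi_{-1}P_1)\,.
\]
These are real-analytic in $(x,L,\zeta)$.
By \eqref{EQMsmall} and the Cauchy estimates, $e^{ms}(F_{x,L}-Z_m)$ is $O(|x|)$ in $C^1$ on $[1,L-1]$. So $F_{x,L}$ is an immersion there if $\mathcal U$ is small.

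Near the two ends, \eqref{EQM} reads
\[
M^{[0]}=e^{-i\zeta B}\exp\big((\ell\tau)^m\tilde c\big)\,,\qquad
M^{[L]}=e^{-i(\zeta-L)B^{[L]}}\exp\big(\tilde d^{(0)}+(\ell\tau)^m\tilde d^{(1)}\big)\,.
\]
In the coordinates $\zeta$ and $L-\zeta$ respectively, these expressions and the series for $q^{[0]}$, $q^{[L]}$ and $\sigma$ are analytic in $(x,\ell,\tau)$.
This holds with values in any $C^j$ on the collars $[1,2]$, which proves (a).
It also shows that $\delta^{-1}P\delta$, $\delta^{-1}\Xi\delta$ and $\sigma$ on the circles $s=0,L$ are analytic in $(x,\ell,\tau)$ with values in $H^1$.

On the middle circle $s=L/2$, each of $M^{[L/2]}$, $q^{[L/2]}$, $LB^{[L/2]}$ and
\[
Lh=h_0+\tau\sum_{j\ge1}(\ell\tau)^{j-1}\big(h_je^{-ij\theta}+h_{-j}e^{ij\theta}\big)
\]
is analytic in $(x,\ell,\tau)$. By \eqref{EQq} and \eqref{EQxi}, so is $L\delta^{-1}\Xi\delta$ on this circle.

\emph{Step 4: every small Willmore neck occurs.}
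Let $f$ satisfy the hypotheses of (b). Then $|\SN^{[s]}|\le C\varepsilon\omega$.
We solve $E^{-1}dE=\alpha$ on the universal cover, with the normalisation
\begin{equation}\label{EQnorm}
(\log E(0))^{(1)}+(\log E(0))^{(0)}+(\log E(L)^{[L]})^{(-1)}=0\,.
\end{equation}
To do so, write $E(s)^{[s]}=e^{\xi(s)}$ along $\theta=0$, with $\xi(s)\in\FL_\R$. The equation becomes
\[
\xi'+m[D,\xi]=\frac{{\rm ad}\,\xi}{1-e^{-{\rm ad}\,\xi}}\,\alpha(\partial_s)^{[s]}\,.
\]
Integrate $\xi^{(1)}$ and $\xi^{(0)}$ forwards from $0$, and $\xi^{(-1)}$ backwards from $L$.
Since $\int\omega\,ds\le C$, this is a contraction in $C^0$, and it yields a solution with $|\xi|\le C\varepsilon$. Extend $E$ using flatness.

Integration around circles gives $E(\zeta+2\pi i)=e^{2\pi B}E(\zeta)$, with $B\in\FL_\R$ constant and $|B^{[s]}|\le C\varepsilon\omega(s)$.
Taking $s=0,L/2,L$ shows that $|B|_*\le C\varepsilon$.
Form $M$ from this $B$ by \eqref{EQM}. The loop $M^{-1}E$ is periodic, and by \eqref{EQMsmall} it has a Birkhoff factorisation $e^qP^{-1}$ with $|q^{[s]}|+|P^{[s]}-I|\le C\varepsilon$.

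Put $\Phi=Me^q=EP$. Then
\[
e^{-q}\partial_{\bar\zeta}e^q=\Phi^{-1}\partial_{\bar\zeta}\Phi=(\lambda-1)P^{-1}\bar\SN P+P^{-1}\partial_{\bar\zeta}P\,.
\]
The left side lies in $\FL_-$ and the right side in $\FL_+$, so both vanish.
Thus $q$ is holomorphic. Comparing powers of $\lambda$ here and in $\Phi^{-1}\Phi'$, we find
\begin{equation}\label{EQP}
\partial_{\bar\zeta}P_0=\bar\SN P_0\,,\qquad\partial_{\bar\zeta}P_1=-P_0^{-1}\bar\SN P_0\,,\qquad\Xi=\lambda^{-1}P_0^{-1}\SN P_0\,.
\end{equation}
The first identity shows that $P_0^{-1}\Pi$ is holomorphic. So
\begin{equation}\label{EQsigma}
\Pi_{\sigma(\zeta)}=\delta(\zeta)^{-1}P_0^{-1}\Pi
\end{equation}
defines a holomorphic function $\sigma=O(\varepsilon)$.

Define $h$ and $b$ by \eqref{EQq}. Then $|b|\le C\varepsilon$, and \eqref{EQxi} and \eqref{EQP} give $|h(\zeta)|\le C\varepsilon\omega(s)$.
These bounds hold on $[-1,L+1]$, and $L\omega(L/2)\le C$. Hence the coefficients in \eqref{EQseries} define a point $x$ with $|x|\le C\varepsilon$.
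By \eqref{EQrecover}, $F_{x,L}=f$. By \eqref{EQP},
\[
\partial_{\bar\zeta}J_{x,L}=-2\tr(\SN\bar\SN)=|A^o|^2e^{2u}\,.
\]

\emph{Step 5: recovering $x$.}
By the $j$-th coefficient of a function we mean the coefficient of $e^{-ij\theta}$, taken on $s=0$ if $j\ge0$ and on $s=L$ if $j<0$.
The point $x$ of Step 4 satisfies the following equations.
\begin{enumerate}
\item[(i)] For $j\ne0$, the $j$-th coefficients of $\delta^{-1}\Xi\delta$ and $\lambda^{-1}\delta^{-1}P_0^{-1}\SN P_0\delta$ agree. The mean of $L\delta^{-1}\Xi\delta$ over $s=L/2$ is $\lambda^{-1}y$.
\item[(ii)] The Iwasawa factor $E$ satisfies \eqref{EQnorm}.
\item[(iii)] For every $j$, the $j$-th coefficients of the two sides of \eqref{EQsigma}, read in the chart, agree.
\end{enumerate}
The second part of (i) defines $y\in\fg^\C$, and $|y|\le C\varepsilon$ by \eqref{EQP}.

Now regard (i)--(iii) as a system for $x$, in which $E$, $P$ and $\Xi$ are built from $x$ as in Step 3, while $\SN$ and $\Pi$ are built from $\ends_{[-1,1]}f\in H^6$.
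By Step 3 the system is analytic in $(x,\ends_{[-1,1]}f,y,\ell,\tau)$.
It holds at $x=0$, $f=Z_m$, $y=0$, $\ell=\tau=0$, and its $x$-derivative there is triangular.
The derivative of (i) is $h$, by \eqref{EQq} and because $\SN=0$.
When $h=0$, the derivative of (ii) is the projection of $b$ to $\FL_\R$ along $\FL_+$, which is an isomorphism $\FL_-\to\FL_\R$.
When $h=b=0$, the derivative of (iii) is $\sigma$.
The analytic implicit function theorem gives $\SK$, and its uniqueness statement proves (b).
\end{proof}

\section{Reduction to finitely many parameters.}\label{SCfin}

We return to a sequence \eqref{EQseq}, decomposed as in Proposition \ref{PRdec}.
Let $\pi_v$ be the normal projection of $f_v$, and let $\Bel$ denote the Beltrami coefficient of a metric with respect to $g_0$.
For an immersion $F$ of a part of $S_v$ which is $C^1$-close to $f_v$, put
\[
\SP_v(F,\beta)=\big(\Bel(F^*\IP\cdot\cdot)-\Bel(g_\beta),\ \pi_v\BW(F)\big)\,.
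\]
This vanishes on an open set exactly when $F$ is $g_\beta$-conformal and Willmore there.
The important point in the next lemma is the factor $r_{v,k}$ in (b).

\begin{lem}\label{LMcorrect}
There are finite-dimensional spaces $Y_v$ of smooth compactly supported sections over $S_v$ and, for large $k$, smooth immersions $\tilde f_k$ of $S(\beta_k,L_k)$ such that:
\begin{enumerate}
\item[(a)] $|\SW(\tilde f_k)-\SW(f_k)|\le CG_k^2$.
\item[(b)] The maps $\tilde f_{v,k}=(\tilde f_k-a_{v,k})/r_{v,k}$ converge to $f_v$ in $C^\infty_{loc}(S_v)$. On each compact set, for large $k$,
\[
\SP_v(\tilde f_{v,k},\beta_k)=c_{v,k}\in Y_v\,,\qquad|c_{v,k}|\le CG_kr_{v,k}\,.
\]
Outside the supports of the $Y_v$, the immersion $\tilde f_k$ is conformal and Willmore.
\item[(c)] After decreasing $\kappa$, $e^{ms}|\nabla^j(T_k^{-1}\tilde f_k-Z_m)|\le C\omega$ on each neck for $0\le j\le6$.
\end{enumerate}
\end{lem}

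\begin{proof}
By Proposition \ref{PRdec}(b), \eqref{EQell} and interpolation, each end of $f_v$ is asymptotic to a similar copy of $Z_{\pm m}$. The relative error decays exponentially with all derivatives, and paired ends have parallel limit planes.
Interpolate between the projections $\pi_v$ in the middle third of each neck to obtain a field of projections $\pi_k$.
Define $\SP$ on the closed surface as above, using $\pi_k$ and $\beta_k$.

Let $r$ be a smooth function comparable to $|df_k|$, with the derivatives of $\log r$ bounded. Note that $r\le C$.
Fix an irrational $\gamma\in(2,3)$. On the domain and target of $\varphi\mapsto\SP(f_k+\varphi)$ use the norms
\[
\vn{\varphi}=\vn{r^{-\gamma}\varphi}_{H^4}\,,\qquad\vn{(\phi_1,\phi_2)}=\vn{r^{1-\gamma}\phi_1}_{H^3}+\vn{r^{4-\gamma}\phi_2}_{L^2}\,,
\]
taken with respect to $g_0$. Since $\gamma<3$, we have $\vn{\SP(f_k)}\le CG_k$.
On a piece of unit size where $r\approx r_0$, the map $f_k/r_0$ is uniformly immersed and, up to translation, bounded in $H^4$. On the same piece $\vn{\varphi/r_0}_{H^4}\le Cr_0^{\gamma-1}\vn\varphi$.
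Summing over such pieces, we see that the first two derivatives of $\varphi\mapsto\SP(f_k+\varphi)$ are bounded on a fixed ball, uniformly in $k$.

Consider the linearisation of $\SP_v$ at $(f_v,0)$, in the corresponding spaces with weight $|df_v|$.
It is triangular with respect to $\varphi=\varphi^\top+\varphi^\perp$.
Its diagonal entries are $\bar\partial$ on tangent fields and the fourth order Jacobi operator on normal fields. The off-diagonal entry is multiplication by $A^o$.
After the natural scaling, the diagonal entries converge on each end to the operators $\partial_{\bar\zeta}$ and $e^{\mp2ms}\Delta e^{\pm2ms}\Delta$ belonging to $Z_{\pm m}$.
These are translation invariant, with integer indicial roots.
As $m\gamma\notin\mathbb Z$, the linearisation is Fredholm by the theorem of Lockhart and McOwen \cite{LM}.
By density its range has a complement $Y_v$ consisting of smooth compactly supported sections. Choose a bounded right inverse modulo $Y_v$.

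We glue these inverses.
Split a given section by a partition of unity which changes in the middle of each neck.
Apply the inverse on each $S_v$, identifying the ranges of $\pi_k$ and $\pi_v$ by projection.
Cut the result off between the middle and three quarters of each adjacent neck, by a function whose derivatives are $O(1/L)$.
The commutators have norm $O(1/L)$.
By Proposition \ref{PRdec}, the linearisations at $f_k$ and at $f_v$ differ by $o(1)$ on the supports of the cutoffs.
A Neumann series now gives a uniformly bounded right inverse of $D\SP(f_k)$ modulo the rescaled spaces $Y_v$.

The contraction principle yields $\tilde f_k=f_k+\varphi_k$, with $\SP(\tilde f_k)$ in the sum of these spaces and $\vn{\varphi_k}+\vn{\SP(\tilde f_k)}\le CG_k$.
Undoing the scaling and using $\gamma>2$,
\[
|c_{v,k}|\le CG_kr_{v,k}^{\gamma-1}\le CG_kr_{v,k}\,.
\]
The map $\tilde f_k$ is conformal for a smooth metric which converges smoothly, and $\pi_k$ is uniformly invertible on its normal spaces.
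So \eqref{EQell} gives scale-invariant bounds for all derivatives of $\tilde f_k$. This proves (b).
On a neck $|\varphi_k|/r\le Cr^{\gamma-1}\le Ce^{-s}$, and (c) follows by interpolation.
Finally, the derivative of $\SW(f_k+t\varphi_k)$ for $0\le t\le1$ is at most
\[
C\,\vn{\SP(f_k+t\varphi_k)}\,\vn{\varphi_k}\,\sup r^{2\gamma-2}\le CG_k^2
\]
in absolute value. This proves (a).
\end{proof}

\begin{prop}[A definable family]\label{PRdef}
There are a bounded definable set $\SZ$ in a Euclidean space and definable functions $W:\SZ\to\R$ and $\mathcal R:\SZ\to[0,\infty)$ such that:
\begin{enumerate}
\item[(a)] $|\frac d{dt}W(z(t))|\le C\,\mathcal R(z(t))\,|z'(t)|$ along every $C^1$ curve in $\SZ$.
\item[(b)] Along a subsequence there are $z_k\in\SZ$ with $|W(z_k)-\SW(f_k)|\le CG_k^2$ and $\mathcal R(z_k)\le CG_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Move the origins of the ends by a large fixed amount, and adjust $T_k$ accordingly.
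The supports of the $Y_v$ then avoid $[-1,\infty)$. By Lemma \ref{LMcorrect}(c), $T_k^{-1}\tilde f_k$ satisfies \eqref{EQsmallneck} with $\varepsilon$ as small as we wish.
Let $K_v$ be $S_v$ with the parts $s>2$ of its ends removed.

Consider the unknowns $\beta$, $F_v\in H^6(K_v)$ and $c_v\in Y_v$, together with, for each neck $e$, two similarities $T_e^\pm$ and $(y_e,\ell_e,\tau_e)\in\fg^\C\times\R^2$.
If $e$ has outer component $v$ and inner component $v'$, put
\[
\mathsf F_e=\big((T_e^+)^{-1}F_v,\,(T_e^-)^{-1}F_{v'}\big)\,,\qquad x_e=\SK\big(\mathsf F_e|_{[-1,1]},y_e,\ell_e,\tau_e\big)\,,
\]
using the coordinates of the two ends.
With the analytic extensions of Proposition \ref{PRneck}(a) evaluated at $(x_e,\ell_e,\tau_e)$, impose
\begin{align}
\SP_v(F_v,\beta)&=c_v&&\text{on }K_v\,,\label{EQs1}\\
\mathsf F_e|_{[1,2]}&=\ends_{[1,2]}F_{x_e}\,,\label{EQs2}\\
\partial_{\bar\zeta}J_{x_e}\,ds\,d\theta&=|A^o_{F_v}|^2d\mu_{F_v}&&\text{on the outer collar }[1,2]\,.\label{EQs3}
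\end{align}
This is an analytic equation $\mathcal E=0$ with values in a product of spaces $H^5\times H^2$, $H^6$ and $L^2$.

By Lemma \ref{LMcorrect} and Proposition \ref{PRneck}(b), each $\tilde f_k$ gives a solution.
For it, $F_v=\tilde f_{v,k}$, and with $T_v(\xi)=a_{v,k}+r_{v,k}\xi$ the similarities are determined by
\begin{equation}\label{EQmatch}
T_vT_e^+(\xi)=T_{v'}T_e^-(e^{mL_e}\xi)\qquad(\xi\in\R^n)\,,
\end{equation}
both sides being equal to $T_k(\xi)$.
The $T_e^\pm$ stay in a compact set, because the $F_v$ converge to immersions and $\mathsf F_e$ is close to $\ends Z_m$.
So a subsequence of these solutions converges to a solution with $F_v=f_v$ and with $\beta$, $c_v$, $\ell_e$, $\tau_e$ all zero.
If $\varepsilon$ was chosen small, this limit lies inside the domain of $\mathcal E$.

Consider $D\mathcal E$ at the limit.
The linearisation of \eqref{EQs1} is triangular with elliptic diagonal entries. So it controls the variation of $F_v$ in $H^6$ away from $s>\frac32$, up to a compact term.
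The right side of \eqref{EQs2} takes values in $H^7$. So the linearisation of \eqref{EQs2} controls this variation in $H^6$ on $[1,2]$, again up to a compact term.
The other unknowns are finite in number.
Hence $D\mathcal E$ has finite-dimensional kernel and closed range.

Project $\mathcal E$ orthogonally onto this range and apply the implicit function theorem.
All solutions near the limit then lie in a finite-dimensional analytic submanifold, in which they form the zero set of the analytic function $\vn{\mathcal E}^2$.
Let $\SZ_0$ be the part of this zero set in a small closed coordinate cube centred at the limit.

Let $\SZ$ consist of the points of $\SZ_0$, together with $a_v\in\R^n$ and $r_v\in\R$, such that
\[
|a_v|\le C\,,\qquad0<r_v\le C\,,\qquad\ell_e>0\,,\qquad\tau_e=L_ee^{-L_e/2}\ \text{ where }L_e=1/\ell_e\,,
\]
and such that \eqref{EQmatch} holds for $T_v(\xi)=a_v+r_v\xi$.
This set is bounded and definable, and each $\tilde f_k$ with $k$ large gives a point $z_k\in\SZ$.

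Every $z\in\SZ$ defines an immersion of the closed surface $S(\beta,L)$.
It equals $T_vF_v$ on $K_v$, and $T_vT_e^+F_{x_e,L_e}$ on the part $[1,L_e-1]$ of the neck $e$.
These definitions agree on the overlaps by \eqref{EQs2} and \eqref{EQmatch}.
On $[1,2]$ the immersion is Willmore by \eqref{EQs1}, and it satisfies \eqref{EQs3}.
Since $F_{x_e,L_e}$ and $J_{x_e,L_e}$ are real-analytic, both facts hold on all of $[1,L_e-1]$. In particular
\[
\int_{[2,L_e-2]}|A^o|^2d\mu=\frac12\int_0^{2\pi}J_{x_e,L_e}\,d\theta\,\Big|_{s=2}^{s=L_e-2}\,.
\]
By \eqref{EQgb} and Proposition \ref{PRneck}(a), the Willmore energy $W(z)$ of this immersion is the restriction of an analytic function on the cube. It is therefore definable.

Put $\mathcal R=\sum_v|c_v|/r_v$. Then (b) follows from Lemma \ref{LMcorrect}.
A $C^1$ curve in $\SZ$ gives a $C^1$ family of immersions of $\Sigma$, once necks of different lengths are identified by stretching their middle parts.
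The operator $\BW$ vanishes on the necks, so
\[
\frac{dW}{dt}=\frac12\sum_v\int_{K_v}\Big\langle\BW(F_v),\,F_v'+\frac{a_v'+r_v'F_v}{r_v}\Big\rangle\,d\mu_{F_v}\,.
\]
By \eqref{EQs1} we have $|\BW(F_v)|\le C|c_v|$. This proves (a).
\end{proof}

\section{Proof of the main theorems}\label{SCproof}

\begin{proof}[Proof of Theorem \ref{TMgrad}]
Near zero each $\psi_p$ is increasing, and
\[
\psi_p(2e)\le2\psi_p(e)\,,\qquad e=o(\psi_p(e))\,,\qquad\psi_p(e)^2=o(e)\,,\qquad\psi_{p+1}=o(\psi_p)\,.
\]
Suppose the theorem fails.
Then there are $f_k$ with $G_k<\psi_k(e_k)$, where $e_k=|\SW(f_k)-E_0|>0$ tends to zero as fast as we please.
By invariance under similarities we may assume \eqref{EQseq}.
Taking $e_k$ small enough, we arrange that
\begin{equation}\label{EQcontra}
G_k=o(\psi_p(e_k))\qquad\text{for every fixed }p\,.
\end{equation}
In particular $G_k^2=o(e_k)$.
So the points $z_k$ of Proposition \ref{PRdef} satisfy $\tilde e_k:=|W(z_k)-E_0|\in[e_k/2,2e_k]$ for large $k$.

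By o-minimality, $|W-E_0|$ therefore takes every small positive value on $\SZ$. Put
\[
\varrho(e)=\inf\{\mathcal R(z):z\in\SZ,\ |W(z)-E_0|=e\}\,.
\]
Definable choice gives a definable curve $z(e)$ with $|W(z(e))-E_0|=e$ and $\mathcal R(z(e))\le\varrho(e)+e$.
It is $C^1$ for small $e$, and Proposition \ref{PRdef}(a) gives
\begin{equation}\label{EQtalweg}
1\le C(\varrho(e)+e)\,|z'(e)|\,.
\end{equation}

Each coordinate $z^i(e)$ is bounded and, near zero, constant or strictly monotone.
In the second case, the inverse of the function $t\mapsto|z^i(1/t)-z^i(0+)|^{-1}$ is eventually bounded by an iterate of $\exp$.
So for some $p$ and all $i$,
\[
z^i(e)-z^i(0+)=o\big(1/\log_p\tfrac1e\big)\,.
\]
The definable function $\psi_p\cdot(z^i)'$ has a limit in $[-\infty,\infty]$ at zero. By l'H\^opital's rule this limit is $0$.
Hence \eqref{EQtalweg} gives $\psi_p(e)\le\varrho(e)+e$ for small $e$.
Taking $e=\tilde e_k$ we find $\frac12\psi_p(e_k)\le CG_k+2e_k$, which contradicts \eqref{EQcontra}.
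\end{proof}

Along \eqref{EQwf}, in any of our ambient spaces,
\begin{equation}\label{EQevol}
\frac d{dt}\SW=-\frac12\vn\BW_2^2\,,\qquad\Big|\frac d{dt}|\Sigma|\Big|\le2\SW^{1/2}\vn\BW_2\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{TMmain}]
Cover $[0,\Lambda]$ by finitely many of the intervals provided by Theorem \ref{TMgrad}.
Adding the corresponding functions $1/\psi_p(|\cdot-E_0|)$, we obtain $\Psi\in L^1(0,\Lambda)$ such that
\[
\Psi(\SW(f))\,|\Sigma|\,\vn{\BW(f)}_2\ge1
\]
whenever $\SW(f)\le\Lambda$ lies outside a finite set of values.
There are only finitely many times at which $\SW$ takes one of these values and $\BW\not\equiv0$. So by \eqref{EQevol},
\[
\int_0^T\frac{\vn\BW_2}{|\Sigma|}\,dt\le-2\int_0^T\Psi(\SW)\frac{d\SW}{dt}\,dt\le2\vn\Psi_{L^1}\,.
\]
By \eqref{EQevol} again, the total variation of $\log|\Sigma|$ is at most $4\Lambda^{1/2}\vn\Psi_{L^1}$.
This gives the area bounds, and then the length bound.
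By \eqref{EQsimon}, the barycentre $\bar f$ satisfies
\[
|\bar f'|=\frac1{|\Sigma|}\Big|\int_\Sigma\partial_tf-(f-\bar f)\IP H{\partial_tf}\,d\mu\Big|\le c|\Sigma|^{-1/2}\vn\BW_2\,.
\]
Together with the diameter bound in \eqref{EQsimon}, this completes (a).

For $\phi\in C^1_c(\R^n)$ we have $|\frac d{dt}\int\phi(f)\,d\mu|\le C\vn\phi_{C^1}\vn\BW_2$, which is integrable in time.
So the area measures converge, and the limit has mass at least $|\Sigma|_0/c$.
The first variations are bounded, so by Allard's compactness theorem every subsequential varifold limit is integral.
An integral varifold is determined by its area measure. Hence the varifolds converge.

The surfaces are connected, and their diameters are bounded below by (a) and \eqref{EQsimon}.
So a small ball $B_\rho$ centred on $f_t(\Sigma)$ contains $j$ disjoint balls of radius $\rho/4j$ centred on $f_t(\Sigma)$.
Summing \eqref{EQsimon2} over these, with $j=j(\Lambda)$ large, gives $\mu(f_t^{-1}(B_\rho))\ge\rho^2/C$.
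This lower bound and the convergence of the measures imply Hausdorff convergence, proving (b).

If $T=\infty$, choose $t_k\to\infty$ with $\vn\BW_2\to0$ and apply Proposition \ref{PRdec} after normalising. The normalising similarities subconverge by (a).
Components with $r_{v,k}\to0$ contribute no area to the limit, and the part $s\ge R$ of a neck has area at most $Ce^{-2R}$.
The remaining components have only outer ends, so they are closed branched Willmore surfaces. This proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CYalt}]
The two cases exclude each other. Suppose that (b) fails.
Since the flow stays in a ball, there is then a $\rho>0$ with $\int_{f_t^{-1}(B_\rho(x))}|A|^2d\mu\le\varepsilon(n)$ for all $x$ and $t$.
If $\varepsilon(n)$ is small, the lifespan theorem \cite[Theorem 1.2]{KS2} gives $T=\infty$, and the interior estimates \cite[Theorem 3.5]{KS1} bound all derivatives of $A$ uniformly.
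By Theorem \ref{TMmain}(a), a sequence $f_{t_k}$ with $t_k\to\infty$ and $\vn\BW_2\to0$ subconverges smoothly, up to reparametrisation, to a Willmore immersion $f_\infty$ of $\Sigma$. Moreover $\SW(f_t)\ge\SW(f_\infty)$ for all $t$.
By \cite[Lemma 4.1]{CFS}, a flow which comes sufficiently close to a closed Willmore immersion, and whose energy never falls below the energy of that immersion, converges smoothly up to reparametrisation.
\end{proof}

For Theorem \ref{TMriem} we transfer small surfaces in $N$ to $\R^3$.
Normal coordinates do not suffice, since the error in $\BW$ is not controlled where curvature concentrates. We adapt the coordinates to the concentration points.
Let $\bar K$ denote the sectional curvature of $N$ on the tangent plane of the surface.

\begin{lem}\label{LMflatten}
Let $N$ be a closed Riemannian 3-manifold. Suppose $f:\Sigma\to N$ has $\SW(f)\le\Lambda$ and sufficiently small area $\ar$. Then there is an immersion $\tilde f:\Sigma\to\R^3$ with
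\[
\Big|\SW(\tilde f)-\SW(f)-\int_\Sigma\bar K\,d\mu\Big|\le c\,\ar^{3/2}\,,\qquad
|\Sigma|_{\tilde f}\,\vn{\BW(\tilde f)}_2\le c\,\ar\big(\vn{\BW(f)}_2+1\big)\,.
\]
The constants depend only on $N$, $\Sigma$ and $\Lambda$.
\end{lem}

\begin{proof}
Embedding $N$ isometrically in a Euclidean space, \eqref{EQsimon} gives $\diam f(\Sigma)\le c\,\ar^{1/2}$.
The functional $\SW+\int\bar K\,d\mu=\frac12\int|A^o|^2d\mu+2\pi\chi(\Sigma)$ is conformally invariant.
The gradient of $\int\bar K\,d\mu$ is bounded pointwise by $c(|\overline{\rm Rm}||A|+|\overline\nabla\,\overline{\rm Rm}|)$.

Near a point of the surface, make a conformal change, with bounded derivatives, for which the Ricci tensor vanishes at that point.
In dimension three the whole curvature tensor then vanishes there.
Take normal coordinates and dilate by $\ar^{-1/2}$.
We obtain a metric $g$ on a fixed ball whose difference $h$ from the Euclidean metric satisfies $\vn h_{C^4}\le\varkappa:=c\,\ar^{3/2}$.
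In this metric the surface has area comparable to one and bounded $\int|A|^2d\mu$, and
\begin{equation}\label{EQresc}
\SW_g=\SW(f)+\int_\Sigma\bar K\,d\mu+O(\varkappa)\,,\qquad\vn{\BW_g}_2\le c\,\ar\big(\vn{\BW(f)}_2+1\big)\,.
\end{equation}
From now on, quantities without a subscript are Euclidean.

Choose successively disjoint balls centred on the surface, each carrying $\int|A|^2d\mu\ge\varepsilon_0/2$, and each of at most twice the infimal admissible radius.
The process stops after a bounded number of steps. Let $\rho$ be the distance to the set of centres $a_1,a_2,\dots$.
A ball of radius $R$ centred on the surface and carrying at least $\varepsilon_0/2$ meets a chosen ball of radius at most $2R$.
So $B_{\rho(x)/4}(x)$ carries less than $\varepsilon_0/2$ for every $x$ on the surface.

We now change coordinates so that $h$ vanishes to first order at each $a_i$.
Suppose this holds at $a_1,\dots,a_{i-1}$, with $\vn h_{C^2}\le c\varkappa$. Put $d_i=\min\{1,|a_i-a_1|,\dots,|a_i-a_{i-1}|\}$.
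Then $|h(a_i)|\le c\varkappa d_i^2$ and $|\partial h(a_i)|\le c\varkappa d_i$.
Take the quadratic change of coordinates which fixes $a_i$ and removes this 1-jet, and cut it off in $B_{d_i/2}(a_i)$.
Its difference from the identity has $j$-th derivatives bounded by $c\varkappa d_i^{3-j}$ for $j\le4$, so the induction continues.
At the end,
\[
|\partial^jh|\le c\varkappa\rho^{2-j}\quad(j\le2)\,,\qquad|\partial^3h|\le c\varkappa\Big(1+\sum_id_i^{-1}\mathbf 1_{B_{d_i}(a_i)}\Big)\,.
\]
Let $\tilde f$ be the surface in the new coordinates.
Then $\SW(\tilde f)=\SW_g+O(\varkappa)$, and $\vn{\partial^3h}_2\le c\varkappa$ by \eqref{EQsimon}.
For small $\varkappa$ the balls $B_{\rho(x)/5}(x)$ carry at most $\varepsilon_0$.

Writing the surface as a graph over its tangent plane at a point, we see that
\begin{multline*}
|\BW_g-\BW|\le c\varkappa\rho^2\big(|\nabla^2A|+|A||\nabla A|+|A|^3\big)\\
+c\varkappa\rho\big(|\nabla A|+|A|^2\big)+c\varkappa(|A|+1)+c|\partial^3h|\,.
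\end{multline*}
Multiply \eqref{EQks} on $B_{\rho(x)/5}(x)$ by $\rho(x)^4$ and sum over a cover with bounded overlap.
This gives $\vn{\BW_g-\BW}_2\le c\varkappa(\vn\BW_2+1)$.
Absorbing, we have $\vn\BW_2\le c\vn{\BW_g}_2+c\varkappa$, and the lemma follows from \eqref{EQresc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TMriem}]
Let $E_0=\lim_{t\to T}\SW(f_t)$, $e(t)=\SW(f_t)-E_0$, $\ar(t)=|\Sigma|_t$ and $c_0=2\max|\bar K|+1$.
Call a time \emph{good} if $e$ and $\ar$ are both below a small fixed threshold, and either $e\ge c_0\ar$ or $N$ has positive sectional curvature.

At a good time, $\SW(\tilde f)-E_0$ is positive and comparable to $e+\ar$, where $\tilde f$ is given by Lemma \ref{LMflatten}.
Theorem \ref{TMgrad} then gives $\psi_p(e+\ar)\le c\,\ar(\vn\BW_2+1)$.
Since $\psi_p(t)/t\to\infty$ as $t\to0$, the term $c\,\ar$ can be absorbed if the threshold is small.
Thus $\psi_p(e+\ar)\le c\,\ar\vn\BW_2$. In particular $\BW\not\equiv0$, and so $e>0$.
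By \eqref{EQevol},
\[
|(\log\ar)'|\le c\,\frac{\vn\BW_2}{\ar}\le c\,\frac{\vn\BW_2^2}{\psi_p(e)}=-2c\,\frac{e'}{\psi_p(e)}\,.
\]
Hence $|(\log\ar)'|$ has finite integral over the set of good times.

If $N$ has positive sectional curvature, then every time near $T$ at which $\ar$ is below the threshold is good. So $\log\ar$ is bounded below, which is (a).

Under the hypotheses of (b), \eqref{EQevol} shows that $\ar(t)\to0$ and that
\[
\ar(t)\le c\int_t^T\vn\BW_2\,dt\le c\,(T-t)^{1/2}e(t)^{1/2}\,.
\]
At times with $e\le c_0\ar$ this gives $\ar\le c(T-t)$.
For any other $t$ near $T$ there is a first later time $t'<T$ with $e\le c_0\ar$, since otherwise all later times would be good and $\log\ar$ would be bounded.
The times in $[t,t')$ are good, so $\ar(t)\le c\,\ar(t')\le c(T-t)$. This proves (b).
\end{proof}

\end{document}
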